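\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\cc}{\mathbf c}
\newcommand{\ccL}{\mathbf c_{\mathrm L}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\bP}{\mathbf P}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bU}{\mathbf U}
\newcommand{\fg}{\mathfrak g}
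\newcommand{\fm}{\mathfrak m}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}

\title{Cutting critical and supercritical Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ang and Gwynne proved that a Liouville quantum gravity (LQG) disk of central charge $\ccL>25$, carrying imaginary geometry fields of total central charge $26-\ccL$, is cut by SLE curves and other local sets into conditionally independent pieces. They asked what happens for $\ccL\le25$.

We prove this Markov property for the critical LQG disk ($\ccL=25$) and every local cut. For $\ccL\in[1,25)$ we prove it for the Liouville field with three boundary insertions, viewed modulo additive constant, under an extra condition on the cut which chordal SLE$_\kappa$ with $\kappa\le4$ satisfies. This includes LQG coupled to $d$ Gaussian free fields for each $d\in\{1,\dots,25\}$. In place of mating of trees, the proof uses an exact factorization of the law of two nested SLE$_{8/3}$ loops.
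\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\textbf{Liouville quantum gravity} (LQG) is a family of random surfaces indexed by a central charge $\ccL=1+6Q^2$. It is \textbf{subcritical} if $\ccL>25$, \textbf{critical} if $\ccL=25$, and \textbf{supercritical} if $\ccL<25$. Polyakov's string in $\R^d$ \cite{Pol} consists of $d$ Gaussian free fields (GFFs) on an LQG surface with $\ccL=26-d$. No positive dimension $d$ is subcritical.

Ang and Gwynne \cite{AG}, confirming a conjecture of Sheffield, found a Markov property for subcritical LQG coupled to several matter fields. Decorate an LQG disk with independent imaginary geometry (IG) fields so that the central charges add up to $26$, and remove a locally defined set. The remaining pieces are then conditionally independent given the germ of the fields along the set, viewed modulo conformal maps \cite[Theorems 1.9 and 3.3]{AG}. Their proof uses mating of trees, which confines it to $\ccL>25$. The critical and supercritical cases are their Problems 5.1 and 5.2.

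We prove the Markov property for the critical disk, and for a natural family of surfaces throughout the supercritical phase. The supercritical statement has two restrictions: the LQG field is taken modulo additive constant, and all but one of the pieces must be \emph{rooted} (Definition~\ref{def-local}). For $\ccL>25$ we get a new proof of the chordal SLE theorem of \cite{AG}.

The closest results that we know of for $\ccL\le25$ concern special cuts, namely CLE$_4$ on the critical disk \cite{AGcrit} and a dependent coupling of CLE$_4$ with a supercritical disk \cite{AGsup}. Markov properties of decorated planar maps are studied in \cite{AFS}.

Our method is related to work on the ghost system, whose central charge is $-26$. Ang, Remy and Sun \cite{ARS} found its partition function in the law of the modulus of a random annulus. Baverez and Jego \cite{BJ} identified it as the Jacobian of the welding map of a single SLE loop. Fan and Sung \cite{FS} deduced quasi-invariance of that welding from an LQG welding theorem. Like them, we use LQG to prove a statement about loops alone, in our case about a pair of loops. Our Gaussian computation follows the partition function formalism of Dub\'edat \cite{Dub}, also used in \cite{AG}, and the gluing of amplitudes in \cite{GKRV}.

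\subsection{LQG surfaces with imaginary geometry fields}

Fix $Q\ge0$, an integer $n\ge0$, and $\chi\in[0,\infty)^n$. Put
\[
\ccL=1+6Q^2,\qquad \cc_k=1-6\chi_k^2,\qquad \cc=\ccL+\cc_1+\dots+\cc_n .
\]
GFFs have covariance $-\log|z-w|+O(1)$ in the bulk. We regard fields as elements of $H^{-1/4}_{\mathrm{loc}}$, so that they can be cut and glued along smooth curves.

A \textbf{configuration} is a triple $\omega=(x,\Phi,\Psi)$. Here $x=(x_1,x_2,x_3)$ are distinct points of $\partial\D$ in counterclockwise order, $\Phi$ is a real field on $\D$, and $\Psi=(\Psi_1,\dots,\Psi_n)$ is an $\R^n$-valued field, taken modulo $2\pi\chi\Z$. Let $V\supset\partial\D$ be connected and relatively open in $\ol\D$. An orientation-preserving homeomorphism $F$ of $\ol\D$ \textbf{carries $\omega$ to $\wt\omega$ on $V$} if it is conformal on $V\cap\D$, sends $x$ to $\wt x$, and
\begin{equation}\label{eq-coord}
\Phi=\wt\Phi\circ F+Q\log|F'|,\qquad \Psi=\wt\Psi\circ F-\chi\arg F'\qquad\text{on }V\cap\D .
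\end{equation}
A continuous branch of $\arg F'$ exists because $F$ is a homeomorphism \cite[Section 2.7]{AG}. Every configuration is carried by a unique M\"obius map to a \textbf{normalized} one, for which $x=(-i,i,-1)$.

Let $a_1,a_2,a_3\in\R^n$ have sum $-2\pi\chi$. Let $m_x$ be the bounded harmonic function whose boundary values start from $\chi\arg(ix_1)$ just after $x_1$, grow at rate $\chi$ counterclockwise, and jump by $a_j$ at $x_j$. Let $\IG_x$ be the law of $m_x$ plus $n$ independent zero-boundary GFFs. This family of laws is M\"obius covariant.

\begin{defn}\label{def-models}
We consider two probability measures $P$ on normalized configurations. In both, $\Psi$ has law $\IG_x$ and is independent of $\Phi$.
\begin{itemize}
\item[(A)] \textbf{The disk}, for $Q=\frac\gamma2+\frac2\gamma$ with $\gamma\in(0,2]$. The surface $(\D,\Phi)$ is the unit boundary length LQG disk (for $\gamma=2$, see \cite[Definition 4.3]{AHPS}). The point $x_1$ is sampled from the boundary length measure $\nu_\Phi$, and $x_2,x_3$ lie at lengths $\frac12,\frac34$ counterclockwise from it. We take $a_1=-2\pi\chi$ and $a_2=a_3=0$.
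\item[(B)] \textbf{The triangle}, for any $Q\ge0$. The field $\Phi$ is a Neumann GFF minus $\sum_j\beta_j\log|\cdot-x_j|$. It is viewed modulo additive constant, and \eqref{eq-coord} is read accordingly. We require $\beta_1+\beta_2+\beta_3=2Q$ and, for each $j$,
\begin{equation}\label{eq-shell}
\Delta(\beta_j)+\Delta'(a_j)=1,\qquad\text{where}\quad \Delta(\beta)=\frac\beta2\Big(Q-\frac\beta2\Big),\quad \Delta'(a)=\frac{|a|^2+2\pi\chi\cdot a}{4\pi^2}.
\end{equation}
\end{itemize}
Let $M=\int\fg_*P\,d\fg$, where $d\fg$ is Haar measure on the M\"obius group of $\D$.
\end{defn}

For $\gamma<2$, model (A) is the setting of \cite{AG}. Condition \eqref{eq-shell} says that each marked point has total conformal weight one. For the string in $\R^d$ we have $n=d$, $\chi=0$ and $Q^2=(25-d)/6$. The case $d=1$ is an instance of (A). For $2\le d\le25$, an instance of (B) is obtained by taking $\beta_j=2Q/3$ and letting the $a_j$ be the sides of an equilateral triangle of side length $2\pi\sqrt{(d+2)/27}$.

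\subsection{Main results}

A \textbf{cut} $\bU$ is a sequence $(U_i)_{i\in\N}$ of disjoint, possibly empty, open subsets of $\D$ whose components are all simply connected. Thus $K=\ol\D\setminus\bigcup_iU_i$ is compact, connected, and contains $\partial\D$, and the cut sorts its complementary components into labeled groups. A cut may also include countably many marked points or curves in $K$.

We sample $\bU$ from a kernel $N(\omega;d\bU)$ such that $\bP=P(d\omega)N(\omega;d\bU)$ is a probability measure. The total mass of $N(\omega;\cdot)$ may depend on $\omega$. Objects defined for normalized configurations are extended to all configurations by M\"obius covariance.

\begin{defn}\label{def-local}
Let $B\subset\D$ be a deterministic closed Jordan domain. Let $\omega,\wt\omega$ be coupled configurations, each with law absolutely continuous with respect to $M$, such that a deterministic $F$ a.s.\ carries $\omega$ to $\wt\omega$ on $\ol\D\setminus B$. The cut is \textbf{local} if in every such situation, a.s.\ $F$ pushes $N(\omega;\cdot)|_{\{K\cap B=\emptyset\}}$ forward to $N(\wt\omega;\cdot)|_{\{K\cap F(B)=\emptyset\}}$.

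The piece $U_i$ is \textbf{rooted} if, when it is nonempty, one can measurably assign to it a probability measure $\fm(\omega,\bU)$ on $U_i$ which charges each component and has the following property. In every situation as above, a.s.\ $F_*\fm(\omega,\bU)=\fm(\wt\omega,F\bU)$ for $N(\omega;\cdot)$-a.e.\ $\bU$ with $(K\cup U_i)\cap B=\emptyset$.
\end{defn}

In model (A) every piece is rooted. Indeed, the LQG area measure $\mu_\Phi$ is finite, has full support, and is conformally covariant (for $\gamma=2$, see \cite[Section 4]{AHPS} and \cite[Theorem 13]{DRSV}), so we can normalize $\mu_\Phi|_{U_i}$. For $\ccL<25$ no such measure exists \cite{BGS}. However, a Jordan domain with three marked points on its boundary is always rooted, by a point mass at its conformal center.

\begin{defn}\label{def-germ}
Let $I\subset\N$. Write $(\omega,\bU)\sim_I(\wt\omega,\wt\bU)$ if some $F$ carries $\omega$ to $\wt\omega$ on a neighborhood of $\ol\D\setminus\bigcup_{i\in I}U_i$ and maps $\bU$ to $\wt\bU$. Let $\cG_I$ be the $\sigma$-algebra of events whose indicator is $\sim_I$-invariant on some set of full $\bP$-measure. Put
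\[
\cF=\cG_\N,\qquad \cH_i=\cG_{\N\setminus\{i\}} .
\]
Define $\cF^-$ in the same way as $\cF$, with $\Psi_1$ deleted from the configuration.
\end{defn}

So $\cF$ records the germ of the decorated surface along $K$. For $\ccL>25$ it is the $\sigma$-algebra used in \cite{AG}; see Remark~\ref{rem-compare}. The $\sigma$-algebra $\cH_i$ records the germ along $K\cup U_i$. It contains every function of the fields in $U_i$ which is invariant under coordinate change, so it determines the \textbf{decorated surface} $(U_i,\Phi,\Psi)/{\sim}$.

We begin with SLE. In the next two theorems $\chi_1=|\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2|$, so $\cc_1$ is the central charge of SLE$_\kappa$. The curve $\eta$ is the flow line ($\kappa<4$), level line ($\kappa=4$) or counterflow line ($\kappa>4$) of $\Psi_1$ plus a constant. In particular, it is independent of $(\Phi,\Psi_2,\dots,\Psi_n)$. We take $K=\eta\cup\partial\D$, with $\eta$ as a marked curve.

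\begin{thm}[Critical phase]\label{thm-critical}
Consider model (A) with $\ccL\ge25$ and $\cc=26$. Let $\eta$ be an $\mathrm{SLE}_\kappa(\rho_L;\rho_R)$ with $\rho_L,\rho_R>-2$, running either from $x_1$ to $x_2$ with $\rho_L+\rho_R=\kappa-6$, or from $x_2$ to $x_1$ with $\rho_L+\rho_R=-2$. Label the components of $\D\setminus\eta$ by any local rule depending only on $(\Phi,\eta)$. Then the surfaces $(U_i,\Phi,\Psi_2,\dots,\Psi_n)/{\sim}$ are conditionally independent given $\cF^-$.
\end{thm}

For $\kappa\le4$ one may, for example, order the components by the $\nu_\Phi$-length of the arc which they share with $\partial\D$.

\begin{thm}[Supercritical phase]\label{thm-super}
Let $\ccL\in(1,25)$, $\cc=26$ and $\kappa\in(0,4]$. There are parameters for model (B) such that the jumps of $\Psi_1$ at $x_1,x_2,x_3$ are $\frac{2\pi}{\sqrt\kappa}$, $-\frac{2\pi}{\sqrt\kappa}-2\pi\chi_1$ and $0$. For any such parameters, let $\eta$ be the ordinary chordal $\mathrm{SLE}_\kappa$ from $x_1$ to $x_2$. Then the surfaces $(U_i,\Phi,\Psi_2,\dots,\Psi_n)/{\sim}$ on the two sides of $\eta$ are conditionally independent given $\cF^-$.
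\end{thm}

Both theorems follow from our general result.

\begin{thm}\label{thm-main}
Let $\cc=26$ and let $\bU$ be a local cut. In model (A), the $\sigma$-algebras $\cH_i$, $i\in\N$, are conditionally independent given $\cF$. The same holds in model (B) if all but at most one of the pieces are rooted.
\end{thm}

\begin{remark}
The proof also applies when $\bP$ is only $\sigma$-finite, after conditioning on any event in $\cF$ of finite positive mass. This is relevant for cuts grown from a point sampled from $\mu_\Phi$, such as a Brownian path, since the critical disk has infinite expected area.
\end{remark}

\begin{remark}
The supercritical disk of \cite{AGsup} is different from model (B). It is one coordinate of a rotation of the pair (critical disk, zero-boundary GFF). So Theorem~\ref{thm-main} with $\gamma=2$, $n=1$ and $\chi=0$ is also a Markov property, for every local cut, for that disk decorated by the other coordinate.
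\end{remark}

\subsection{Main ideas of the proof}

We cut first along a \emph{seam}, which is the core curve of the annulus between two nested SLE$_{8/3}$ loops. A seam is analytic, so Gaussian calculus applies along it. It is also locally defined, by conformal restriction.

\medskip\noindent\textbf{Step 1.} Fix a seam. The law of the fields along it couples the conformal structures on its two sides only through a scalar factor, which depends on the model only through $\cc$ (Section~\ref{sec-gauss}).

\medskip\noindent\textbf{Step 2.} For pure gravity ($\ccL=26$, $n=0$), the loop welding theorem of \cite{AHS23} shows that the law of the seam cancels this factor. The law of the seam does not depend on the model, so the cancellation occurs whenever $\cc=26$ (Section~\ref{sec-ghost}). For other values of $\cc$ a nontrivial interaction remains (Section~\ref{sec-sharp}).

\medskip\noindent\textbf{Step 3.} We can therefore resample the inside of a seam reversibly. Doing this in $U_i$ defines a Markov chain whose invariant $\sigma$-algebra is $\cG_{\{i\}}$. Moves in different pieces commute, and this gives conditional independence (Section~\ref{sec-proofs}). The LQG metric is not needed.

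\section{Preliminaries}

We use the word ``law'' also for infinite measures, and we often omit constant factors. A measure or kernel is \emph{s-finite} if it is a countable sum of finite ones.

\subsection{The Liouville field}

Let $h$ be a Neumann GFF on $\D$ with mean zero on $\partial\D$. The \textbf{Liouville field} $\LF_Q$ is the law of $h+t$, where $t$ is sampled independently from $e^{-Qt}dt$. Write $\Phi_\eps$ for semicircle averages. By Girsanov's theorem,
\[
\LF_Q^{\beta,x}:=\lim_{\eps\to0}\prod_j\eps^{\beta_j^2/4}e^{\beta_j\Phi_\eps(x_j)/2}\,\LF_Q
\]
is $\prod_{j<k}|x_j-x_k|^{-\beta_j\beta_k/2}$ times the law of $h-\sum_j\beta_j\log|\cdot-x_j|+t$, with $t$ sampled from $e^{(\sum_j\beta_j/2-Q)t}dt$.

For $\gamma\in(0,2]$, let $\QD$ be the law of the surface $(\D,\Phi+t)$, where $\Phi$ is a unit boundary length disk and $t$ is sampled from $e^{-Qt}dt$.

\begin{lemma}\label{lem-unif}
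For $\gamma\in(0,2]$, applying a Haar-distributed M\"obius map to an embedding of $\QD$ gives a constant multiple of $\LF_Q$.
\end{lemma}

\begin{proof}
For $\gamma<2$ this is \cite[Theorem 1.2]{AHS24}. To let $\gamma\uparrow2$, divide the length measure by $2(2-\gamma)$. This changes $\QD$ only by a constant factor. With this normalization, $\nu_h$ converges in probability to the critical length measure \cite[Section 4]{APS}. Also, suitable embeddings $(\Phi,\nu_\Phi)$ of the unit boundary length disk converge in law to the critical one, in $H^{-1}_{\mathrm{loc}}$ and the weak topology \cite[Lemma 4.5]{AHPS}.

The conformal barycenter $b(\nu)\in\D$ of a measure on $\partial\D$ is M\"obius equivariant, and continuous at non-atomic measures \cite{DE}. Fix $\varrho\in C_c^\infty(\D)$ with integral one. Let $H(\Phi,\nu)$ be bounded and continuous, and vanish unless $((\Phi,\varrho),\log\nu(\partial\D),b(\nu))$ lies in a given compact subset of $\R^2\times\D$. For $\gamma<2$,
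\[
\LF_Q[H(\Phi,\nu_\Phi)]=C_\gamma\,\mathbb E\iint H\big(\fg\Phi+t,\,e^{\gamma t/2}\fg_*\nu_\Phi\big)\,e^{-Qt}\,dt\,d\fg ,
\]
where on the right $\Phi$ is the unit boundary length disk. The left side converges by dominated convergence. On the right, $t$ is confined to a bounded set, and $\fg$ to a compact set whose Haar measure does not depend on $b(\nu_\Phi)$. So the double integral is bounded, and continuous in $(\gamma,\Phi,\nu_\Phi)$ at non-atomic $\nu_\Phi$. Its expectation therefore converges. Hence $C_\gamma$ has a limit in $(0,\infty)$ and the identity holds at $\gamma=2$. Such functions $H$ determine both measures.
\end{proof}

Let $M^+$ be obtained from $M$ by adding an independent Lebesgue-distributed constant to $\Phi$. Put $Z(x)=\prod_{j<k}|x_j-x_k|^{a_j\cdot a_k/(2\pi^2)}$, which equals $1$ in model (A).

\begin{lemma}\label{lem-M}
Up to a constant factor,
\[
M^+=\begin{cases}\nu_\Phi(\partial\D)^{2Q/\gamma-1}\,\LF_Q(d\Phi)\,\nu_\Phi(dx_1)\,\IG_x(d\Psi)&\text{in model (A)},\\[2pt]
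Z(x)\,dx_1dx_2dx_3\,\LF_Q^{\beta,x}(d\Phi)\,\IG_x(d\Psi)&\text{in model (B)}.\end{cases}
\]
\end{lemma}

\begin{proof}
Case (A) follows from Lemma~\ref{lem-unif}. In case (B), the law of $\Phi$ modulo constants is M\"obius covariant in $x$, because $\sum_j\beta_j=2Q$ and $|\fg(z)-\fg(w)|^2=|\fg'(z)\fg'(w)||z-w|^2$. From $\sum_j\beta_j=2Q$ and $\sum_ja_j=-2\pi\chi$ we get
\[
\Delta(\beta_3)=\Delta(\beta_1)+\Delta(\beta_2)-\tfrac12\beta_1\beta_2,\qquad \Delta'(a_3)=\Delta'(a_1)+\Delta'(a_2)+\tfrac1{2\pi^2}a_1\cdot a_2 ,
\]
and likewise for the other pairs. By \eqref{eq-shell}, the weight of $x$ in the stated formula is therefore $\prod_{j<k}|x_j-x_k|^{-1}$. This is the density of Haar measure.
\end{proof}

\subsection{The SLE$_{8/3}$ loop}

Werner \cite{Wer} constructed a $\sigma$-finite measure $W$ on simple loops with the \textbf{conformal restriction} property: any conformal map between two domains, simply connected or not, sends $W$ restricted to the first to $W$ restricted to the second. The loops going around any given annulus have positive mass. Almost every loop is conformally removable \cite{JS,RS}.

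Let $\gamma=\sqrt{8/3}$, so that $\ccL=26$, and disintegrate $\QD=\int\QD(\ell)\,d\ell$ over the boundary length. We use the following case of \cite[Theorem 1.1]{AHS23}. \emph{The quantum sphere with an independent loop from $W$ has the same law, up to a constant, as the conformal welding of a pair of disks from $\int\ell\,\QD(\ell)\times\QD(\ell)\,d\ell$, welded according to length starting from independent uniform boundary points.}

\begin{lemma}\label{lem-weld}
Let $\gamma=\sqrt{8/3}$. Sample a disk from $\QD$, a loop in it from $W$, and a uniform point on the loop according to quantum length. Let $\cD$ and $\cO$ be the surfaces inside and outside the loop, each marked by this point, and let $\ell$ be the length of the loop. Then $\cD$ and $\cO$ are welded according to length. Their joint law is $\QD(d\cD)\,\Gamma(\ell;d\cO)$ for an s-finite kernel $\Gamma$, where the marked point of $\cD$ is uniform.
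\end{lemma}

\begin{proof}
Take the quantum sphere with two disjoint loops $\eta_0,\eta_1$ from $W\times W$. Apply the welding theorem to $\eta_0$, and discard the side not containing $\eta_1$. By conformal restriction we obtain the setting of the lemma, weighted by a positive function of the length of $\eta_0$.

Now apply the welding theorem to $\eta_1$ instead. It shows that $\cD$ can be replaced by an independent, uniformly marked disk of length $\ell$ without changing the law. The weight above is a function of $\cO$, so it can be removed. Finally, adding a constant to the field preserves null sets and rescales $\ell$, so the law of $\ell$ has the same null sets as Lebesgue measure. We obtain $\Gamma$ by disintegrating the s-finite law of $\cO$ over $\ell$.
\end{proof}

\subsection{Seams}

Let $f:\Sone\to\D$ be a counterclockwise real-analytic embedding. It splits $\D$ into an inner disk and an outer annulus. Let $G^\inn$ map the inner disk conformally onto $\D$, in such a way that $L:=G^\inn\circ f$ fixes $1,i,-1$. Let $G^\out$ map the outer annulus conformally onto some $\{r<|z|<1\}$, preserving $\partial\D$, in such a way that $R:=G^\out\circ f$ satisfies $R(1)>0$.

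Analytic weldings exist and are unique. So $L$ and $R$ can be prescribed independently, and together they determine $f$ up to a M\"obius map. Let $f_{L,R}$ be the representative with $f(1)=0$ and $f'(1)>0$.

For a configuration $\omega$, its \textbf{exterior} $\omega^\out$ is the image under $G^\out$ of the marked points and of the fields in the outer annulus. Its \textbf{interior} is defined in the same way using $G^\inn$. Its \textbf{trace} is
\[
y=(y^0,\dots,y^n)=\big(\Phi\circ f+Q\log|f'|,\ \Psi\circ f-\chi\arg f'\big)\quad\text{on }\Sone .
\]
We define the trace by a fixed limiting procedure from $\{|z|>1\}$, so that it is a function of $(R,\omega^\out)$.

\begin{defn}
A \textbf{seam} is a conformal map $f$ from an annulus $\{e^{-\tau}<|z|<e^\tau\}$ onto the region between two disjoint nested loops in $\D$, sending the inner circle to the inner loop. Let $\cW$ be the law of the seam obtained by sampling the two loops from $W\times W$ and choosing the rotation of $f$ uniformly.
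\end{defn}

We apply the notation above to $f|_{\Sone}$. The \emph{hull} of a seam is the closed region bounded by its outer loop, and a seam is \emph{in} a set if its hull is. By conformal restriction, conformal maps defined near the closed annuli preserve $\cW$.

The measure $\cW$ is $\sigma$-finite and M\"obius invariant. Hence $\cW=\int\fg_*\cW_0\,d\fg$ for a $\sigma$-finite measure $\cW_0$ on seams of the form $f_{L,R}$. We view $\cW_0$ as a measure on triples $(\tau,L,R)$. Since Haar measure is invariant under $\fg\mapsto\fg^{-1}$, Fubini's theorem gives
\begin{equation}\label{eq-gauge}
(P\times\cW)[H]=(M\times\cW_0)[H]\quad\text{for every M\"obius-invariant }H(\omega,f)\ge0 .
\end{equation}
By Lemma~\ref{lem-unif}, the same holds with $\QD$ and $\LF_Q$ in place of $P$ and $M$.

\section{Proofs of main theorems}\label{sec-proofs}

The input for this section is the following factorization, which we prove in Section~\ref{sec-seam}. It holds for every value of $\cc$.

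\begin{thm}\label{thm-seam}
There are a probability measure $\lambda$, a probability kernel $\alpha^\inn$, an s-finite kernel $\alpha^\out$ and a real function $\cA$, none depending on the model, such that the following holds. In each model, the law of $(\tau,L,R,\omega^\out)$ under $M^+\times\cW_0$ is
\begin{equation}\label{eq-seam}
e^{(26-\cc)\cA(L,R)/6}\;r(\tau,L,y)\;\lambda(d\tau)\,\alpha^\inn_\tau(dL)\,\alpha^\out_\tau(dR)\,M_R(d\omega^\out),
\end{equation}
for some measures $M_R$ and some function $r>0$ which is unchanged when constants are added to $y$. Given these variables, the interior consists of $n+1$ independent zero-boundary GFFs plus harmonic functions determined by $(L,y)$.
\end{thm}

For the rest of this section, $\cc=26$ and $\bU$ is a local cut. We write $X=(\omega,\bU)$.

\subsection{Resampling inside a seam}

Let $f$ be a seam in $U_i$. A \textbf{proposal} is a sample $\wt L$ from $\alpha^\inn_\tau$, together with $n+1$ independent zero-boundary GFFs on $\D$. It defines a \textbf{move} $(X,f)\mapsto(\wt X,\wt f)$ as follows. Let $\wt f=f_{\wt L,R}$, with the same $\tau$. Let $\wt\omega$ have exterior $\omega^\out$, and let its interior be the proposed GFFs plus the harmonic functions determined by $(\wt L,y)$. Then normalize $(\wt\omega,\wt f)$ by a M\"obius map.

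The conformal map between the two outer annuli extends to a homeomorphism $F$ of $\ol\D$, which carries $\omega$ to $\wt\omega$ outside $f(\Sone)$. We put $\wt\bU=F\bU$. This does not depend on the extension.

Let $\bJ_i$ be the law of $((X,f),(\wt X,\wt f))$ when $(X,f)$ is sampled from $\bP\times\cW$ restricted to seams in $U_i$, weighted by the Metropolis factor
\[
\mathfrak a=\min\big\{1,\ r(\tau,\wt L,y)/r(\tau,L,y)\big\}>0 .
\]

\begin{lemma}\label{lem-rev}
The measure $\bJ_i$ is symmetric under exchanging $(X,f)$ and $(\wt X,\wt f)$.
\end{lemma}

\begin{proof}
First ignore the cut and start from $M^+\times\cW_0$. By Theorem~\ref{thm-seam}, the weighted law can be described as follows. Sample $(\tau,R,\omega^\out)$ from $\lambda(d\tau)\alpha^\out_\tau(dR)M_R(d\omega^\out)$. Take two independent proposals, one for the old interior and one for the new. Weight by $\min\{r(\tau,L,y),r(\tau,\wt L,y)\}$. This description is symmetric. In particular, $\wt f$ is a.e.\ a seam.

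The move commutes with adding a constant to $\Phi$, and $\mathfrak a$ is unaffected by this. In model (A) the move also preserves the boundary length. So we may factor out the Lebesgue constant, and the symmetry holds for $M\times\cW_0$. By \eqref{eq-gauge} it holds for $P\times\cW$.

To add the cut, fix $(\tau,L,\wt L,R)$ and work before normalizing. Then $F$ is deterministic. The law of $\omega$ is absolutely continuous with respect to $M$, and by symmetry so is that of $\wt\omega$. So Definition~\ref{def-local} applies, with $B$ the closed inner disk of $f(\Sone)$. Since $F$ maps the hull of $f$ to the hull of $\wt f$, it pushes $N(\omega;\cdot)|_{\{f\text{ in }U_i\}}$ forward to $N(\wt\omega;\cdot)|_{\{\wt f\text{ in }U_i\}}$.
\end{proof}

We also need several moves at once. For indices $i_1,\dots,i_k$, not necessarily distinct, sample $(X,f_1,\dots,f_k)$ from $\bP\times\cW^k$, restricted to the event that the hulls are disjoint and each $f_l$ is in $U_{i_l}$. Give each seam an independent proposal. Call the resulting measure $\bP_{i_1,\dots,i_k}$.

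\begin{lemma}\label{lem-many}
Under $\bP_{i_1,\dots,i_k}$ the $k$ moves commute. After any subset of them, the new $X$, together with the images of the unused seams and their proposals, has a law which is absolutely continuous with respect to the corresponding measure for the unused indices.
\end{lemma}

\begin{proof}
The map $F$ of one move is conformal near the other hulls. So it preserves $(\tau,L,y)$ for each of the other seams. In any order, the moves therefore glue the same new interiors to the same remaining surface.

After one move, the law of $\wt X$ is absolutely continuous with respect to $\bP$, by Lemma~\ref{lem-rev} and $\mathfrak a>0$. Given this move, $F$ sends the law of the other seams to a restriction of $\cW^{k-1}$, and their proposals still have the correct laws. Now induct on the number of moves.
\end{proof}

\subsection{Germ $\sigma$-algebras as invariant $\sigma$-algebras}

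Call a function $H$ \textbf{$i$-invariant} if $H(X)=H(\wt X)$ holds $\bJ_i$-a.e. By Lemma~\ref{lem-rev}, this property is unaffected by changing $H$ on a $\bP$-null set.

\begin{lemma}\label{lem-germ}
A bounded measurable function $H$ is $\cG_I$-measurable if and only if it is $i$-invariant for every $i\in I$.
\end{lemma}

\begin{proof}
For $i\in I$, a move in $U_i$ gives $X\sim_I\wt X$. Both marginals of $\bJ_i$ are absolutely continuous with respect to $\bP$. This proves the forward implication.

Conversely, suppose that $H$ is $i$-invariant for all $i\in I$. By Lemma~\ref{lem-many}, there is a set $\Omega_0$ of full $\bP$-measure with the following property. For each $X\in\Omega_0$, each $k$, each $i_1,\dots,i_k\in I$, and a.e.\ choice of seams and proposals, performing all $k$ moves leaves $H$ unchanged.

Let $X,X'\in\Omega_0$ with $X\sim_IX'$, witnessed by a map $F$ on a neighborhood $V$. The compact set $\ol\D\setminus V$ lies in finitely many components of $\bigcup_{i\in I}U_i$. Each of these is simply connected, so it contains an annulus in $V$ surrounding its part of $\ol\D\setminus V$. Choose one seam going around each of these annuli. Such tuples have positive $\cW^k$-measure, and $F$ maps them in a measure-preserving way to tuples of seams for $X'$.

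Use the same proposals for a tuple and for its image. Outside the curves $f_l(\Sone)$ the two configurations agree via $F$, and inside they receive the same new interiors. So the moves lead from $X$ and from $X'$ to the same normalized configuration and cut. Hence $H(X)=H(X')$.
\end{proof}

\begin{remark}\label{rem-compare}
For $\ccL>25$, the $\sigma$-algebra of \cite{AG} consists of the events which are determined, for every $\eps>0$, by the decorated surface on the $\eps$-neighborhood of $K$ in the LQG metric. This metric is local, is conformally covariant, and induces the Euclidean topology \cite[Section 2.4]{AG}. So a.e.\ move preserves that surface for small $\eps$, and such events lie in $\cF$ by Lemma~\ref{lem-germ}. Conversely, on a set of full measure, an event of $\cF$ is determined by each of these surfaces. Thus, for the same marks, the two $\sigma$-algebras agree up to null sets.
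\end{remark}

\subsection{Commuting projections: proof of Theorem~\ref{thm-main}}

Let $\pi_i$ be conditional expectation given $\cG_{\{i\}}$, acting on $L^2(\bP)$. By Lemma~\ref{lem-germ}, its range is the space of $i$-invariant functions.

\begin{lemma}\label{lem-commute}
If $U_i$ is rooted and $j\ne i$, then $\pi_i\pi_j=\pi_j\pi_i$.
\end{lemma}

\begin{proof}
Fix a positive probability density $\rho_0$ for $\cW$ which is invariant under rotations of $\D$. For $z\in U_i$, let $G_z$ map the component containing $z$ conformally onto $\D$, with $G_z(z)=0$. For a seam $f$ in $U_i$, put
\[
\rho(X,f)=\int\rho_0(G_z\circ f)\,\fm(dz),
\]
where the integral is over the component containing $f$. If $U_i\neq\emptyset$, this is a positive probability density for $\cW$ on seams in $U_i$. Define
\begin{equation}\label{eq-T}
TH(X)=H(X)+\int_{\{f\text{ in }U_i\}}\mathbb E\Big[\mathfrak a\,\min\{\rho(X,f),\rho(\wt X,\wt f)\}\,\big(H(\wt X)-H(X)\big)\Big]\,\cW(df),
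\end{equation}
where the expectation is over the proposal. The total jump rate is at most one, so $T$ is a Markov operator. By Lemma~\ref{lem-rev} it is self-adjoint, and
\[
\langle H,H-TH\rangle=\frac12\int\min\{\rho(X,f),\rho(\wt X,\wt f)\}\,\big(H(\wt X)-H(X)\big)^2\,d\bJ_i .
\]
So the fixed vectors of $T$ are exactly the $i$-invariant functions. By the mean ergodic theorem, $\pi_i$ is the strong limit of $\frac1k\sum_{l<k}T^l$.

We claim that $T$ preserves $j$-invariance. Work under $\bP_{i,j}$. Let $\wt X$, $X'$ and $\wt X'$ be the results of the move in $U_i$, the move in $U_j$, and both moves. The move in $U_j$ is conformal on $U_i$. So it matches the seams in $U_i$ for $X$ with those for $X'$, preserving $\cW$, the law of the proposal, and $\mathfrak a$.

By Lemma~\ref{lem-many}, each of the moves $X\mapsto X'$ and $\wt X\mapsto\wt X'$ has a law which is absolutely continuous with respect to $\bJ_j$. Hence, if $H$ is $j$-invariant, then $H(X)=H(X')$ and $H(\wt X)=H(\wt X')$ a.e. These two moves also a.e.\ transport $\fm$, by Definition~\ref{def-local} applied as in the proof of Lemma~\ref{lem-rev}. So they preserve both values of $\rho$. Thus every term in \eqref{eq-T} is the same for $X$ and $X'$, which proves the claim.

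It follows that $\pi_i\pi_j=\pi_j\pi_i\pi_j$. Taking adjoints completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Of any two pieces at least one is rooted, so all the $\pi_i$ commute. Let $H$ be bounded and $\cH_i$-measurable. For $j\ne i$ we have $\pi_jH=H$, and so $\pi_j\pi_iH=\pi_iH$. Thus $\pi_iH$ is $j$-invariant for every $j\in\N$. By Lemma~\ref{lem-germ} it is $\cF$-measurable. Therefore $\cH_i$ is conditionally independent of $\cG_{\{i\}}$ given $\cF$. This holds for every $i$, and $\cG_{\{i\}}$ contains $\cH_j$ for all $j\ne i$, so the theorem follows.
\end{proof}

\subsection{Proofs of remaining theorems}

We use two standard facts about a flow, level or counterflow line $\eta$ of $\Psi_1$ \cite{MS,SS,WW}, as does the proof of \cite[Theorem 1.9]{AG}. First, until it leaves a given relatively open set, $\eta$ is determined by the field in that set, in a way compatible with \eqref{eq-coord}. So the cuts in Theorems~\ref{thm-critical} and~\ref{thm-super} are local. Second, given $\eta$, the field $\Psi_1$ is a zero-boundary GFF on $\D\setminus\eta$ plus a function of $\eta$.

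\begin{lemma}\label{lem-forget}
In the settings of Theorems~\ref{thm-critical} and~\ref{thm-super}, $\cF=\cF^-$ up to null sets.
\end{lemma}

\begin{proof}
Clearly $\cF^-\subset\cF$. Let $H$ be bounded and $\cF$-measurable, and let $X^-$ be $X$ with $\Psi_1$ deleted. Condition on $X^-$. Adding a function in $C_c^\infty(\D\setminus\eta)$ to $\Psi_1$ preserves conditional null sets, and it preserves the $\sim_\N$-class of $X$. So $H$ is a.s.\ invariant under a dense subspace of the Cameron--Martin space of $\Psi_1$, and hence is conditionally a.s.\ constant. Thus $H=H^-(X^-)$ a.s.

Moves act on each field separately, and the law of a proposal does not depend on the fields. So moves make sense for $X^-$, and $H^-$ is invariant under them. The proof of the converse in Lemma~\ref{lem-germ}, applied to $X^-$, shows that $H^-$ is $\cF^-$-measurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-critical}]
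The listed values of $\rho_L,\rho_R$ are those produced by the boundary data of $\Psi_1$ \cite[Section 3.4]{AG}. Apply Theorem~\ref{thm-main} and Lemma~\ref{lem-forget}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-super}]
Map to the upper half-plane, sending $x_1$ to $0$ and $x_2$ to $\infty$. Then $\Psi_1$ plus a suitable constant has boundary values $\mp\pi/\sqrt\kappa$ on $\R_\mp$, so its flow or level line is an ordinary SLE$_\kappa$. One side of $\eta$ is a Jordan domain with $x_1,x_2,x_3$ on its boundary, and hence is rooted. Theorem~\ref{thm-main} and Lemma~\ref{lem-forget} give the conditional independence.

It remains to find the parameters. Since $\ccL<25$, we have $n\ge2$. Give $\R\times\R^{n-1}$ the quadratic form $q(b,e)=|e|^2-b^2$. Let $p_j$ have first coordinate $Q-\beta_j$, followed by the last $n-1$ coordinates of $a_j/\pi+\chi$. The constraints become
\[
p_1+p_2+p_3=p:=(Q,\chi_2,\dots,\chi_n),\qquad q(p_j)=q_j ,
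\]
for certain real numbers $q_j$, and the prescribed jumps of $\Psi_1$ give $q_1=q_2$.

Work in a plane of signature $(1,1)$ containing $p$. The set $\{q=q_3\}$ is unbounded in both null directions, and $p\ne0$. So we can choose $p_3$ in this set such that $s=p-p_3$ satisfies $|q(s)|>4|q_1|$. Let $s^\perp$ be $q$-orthogonal to $s$, with $q(s^\perp)=-q(s)$. Take $p_{1,2}=s/2\pm ts^\perp$, where $t$ solves $(\frac14-t^2)q(s)=q_1$.
\end{proof}

\section{Factorization along a seam}\label{sec-seam}

We prove Theorem~\ref{thm-seam} in Sections~\ref{sec-gauss} and~\ref{sec-ghost}. In Section~\ref{sec-sharp} we show that the interaction in \eqref{eq-seam} disappears only when $\cc=26$.

\subsection{The fields along a fixed curve}\label{sec-gauss}

Here a \emph{model} is either $M^+$ as in Lemma~\ref{lem-M}, or $\LF_Q$ with $n=0$ and no marked points.

\begin{prop}\label{prop-gauss}
There are functions $C(L,R)>0$ and $\cA(L,R)$, not depending on the model, such that the following holds. In each model, the law of $\omega^\out$ for the curve $f_{L,R}$ is
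\begin{equation}\label{eq-gauss}
C(L,R)\,e^{-(\cc-1)\cA(L,R)/6}\;r_1(L,y)\,M_R(d\omega^\out),
\end{equation}
for some measures $M_R$ and some function $r_1>0$ which is unchanged when constants are added to $y$. The conditional law of the interior is as in Theorem~\ref{thm-seam}.
\end{prop}

\begin{proof}
The last assertion is the Markov property of the GFF, since the terms added in \eqref{eq-coord} are harmonic. For the rest, write $f=f_{L,R}$. In Steps 1--3 we fix $x$ and work with the measure $\LF_Q\times Z(x)\IG_x$. We remove the $2\pi\chi\Z$ ambiguity in $y$ by fixing the boundary values of the exterior field and a branch of $\arg R'$. These choices depend only on $(R,G^\out(x))$.

\medskip\noindent\emph{Step 1: the law of the trace.}
For one-forms write $\|\theta\|^2=\frac1{2\pi}\int\theta\wedge*\theta$, and on $\Sone$ use the inner product of normalized arc length. Write $\ol\Phi$ for the mean of $\Phi$ on $\partial\D$. For piecewise smooth $\Phi$ and $\Psi-m_x$, the latter vanishing on $\partial\D$, define the action
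\[
S(\Phi,\Psi)=\tfrac12\|d\Phi\|^2+Q\ol\Phi+\tfrac12\|d\Psi\|^2_\reg .
\]
Here ``reg'' means that we remove the $\eps$-balls around the $x_j$, add $\sum_j\frac{|a_j|^2}{2\pi^2}\log\eps$, and let $\eps\to0$. Up to sign, the harmonic conjugate of $m_x$ is $\frac1\pi\sum_ja_j\log|\cdot-x_j|$. So Green's formula gives
\begin{equation}\label{eq-Z}
\exp\big(-\tfrac12\|dm_x\|_\reg^2\big)=\mathrm{const}\cdot Z(x),\qquad \|d\Psi\|_\reg^2=\|dm_x\|^2_\reg+\|d(\Psi-m_x)\|^2 .
\end{equation}

Let $\Lambda_L$ be the Dirichlet-to-Neumann operator of the inner disk, pulled back to $\Sone$ by $f$. Let $\Lambda_R^{\mathrm N}$ and $\Lambda_R^{\mathrm D}$ be those of the outer annulus, with Neumann and Dirichlet conditions on $\partial\D$. Let $\Lambda_0$ be that of $\D$. Each of the first three differs from $\Lambda_0$ by a smoothing operator. Indeed, the kernel of $\Lambda_L-\Lambda_0$ is a multiple of the analytic function
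\begin{equation}\label{eq-kernel}
\frac{|L'(z)L'(w)|}{|L(z)-L(w)|^2}-\frac1{|z-w|^2},
\end{equation}
and the Fourier multipliers of a round annulus differ from those of a disk by exponentially small amounts.

Let $\Pi$ be the projection onto constants, and put $B_*=2\Lambda_0+\Pi$. Define the Fredholm determinants
\[
C(L,R)^2=\det\big((\Lambda_L+\Lambda_R^{\mathrm N})(2\Lambda_0)^{-1}\big),\qquad D(L,R)=\det\big((\Lambda_L+\Lambda_R^{\mathrm D})B_*^{-1}\big),
\]
the first on functions of mean zero. Let $\mu_*$ be the following product measure. The component $y^0$ is a Lebesgue constant plus a centered Gaussian field with covariance $(2\Lambda_0)^{-1}$ on functions of mean zero. The components $y^1,\dots,y^n$ are centered Gaussian fields with covariance $B_*^{-1}$. Put $S_*(y)=\langle y^0,\Lambda_0y^0\rangle+\frac12\sum_{k\ge1}\langle y^k,B_*y^k\rangle$.

For smooth $y$, let $S_{\min}(y)$ be the minimum of $S$ over fields with trace $y$. Then $S_{\min}-S_*$ is a quadratic polynomial with smooth kernels, so it extends continuously to distributions. We claim that the law of $y$ is
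\begin{equation}\label{eq-trace}
\mathrm{const}\cdot C(L,R)\,D(L,R)^{n/2}\,e^{S_*(y)-S_{\min}(y)}\,\mu_*(dy).
\end{equation}
Indeed, the trace of $\Psi$ is Gaussian with smooth mean and inverse covariance $\Lambda_L+\Lambda_R^{\mathrm D}$. By \eqref{eq-Z}, the weight $Z(x)$ accounts for the minimal value of its action. The measure $\LF_Q$ is a Neumann GFF plus a Lebesgue constant, weighted by $e^{-Q\ol\Phi}$. Before weighting, its trace has a Lebesgue constant mode and inverse covariance $\Lambda_L+\Lambda_R^{\mathrm N}$ on the other modes. Completing the square shows that the conditional expectation of $e^{-Q\ol\Phi}$ given the trace is
\[
\exp\Big(\min\tfrac12\|d\Phi\|^2-\min\big(\tfrac12\|d\Phi\|^2+Q\ol\Phi\big)\Big),
\]
where both minima are over fields with that trace. Now \eqref{eq-trace} follows from the Cameron--Martin formula and the formula for a trace class change of covariance.

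The same computation gives the conditional law of the outer fields given $y$. They equal the minimizer, which is an affine function of $y$, plus GFFs which vanish on $f(\Sone)$ and have Neumann (for $\Phi$) or Dirichlet (for $\Psi$) conditions on $\partial\D$.

\medskip\noindent\emph{Step 2: splitting the action.}
For each $L$, choose a smooth conformal metric on $\ol\D$ which near $\partial\D$ is the image of $|dz|^2/|z|^2$ under the analytic extension of $L$. For each $R$, choose in the same way a metric on the corresponding round annulus, prescribed near its inner circle. These choices can be made measurably, using cutoff functions. The two metrics glue to a smooth metric $g=e^{2\sigma}|dz|^2$ on $\ol\D$. Define
\[
\cA(L,R)=\tfrac12\|d\sigma\|^2+\ol\sigma .
\]
By \eqref{eq-coord} and the Cauchy--Riemann equations, the function $\varphi=\Phi-Q\sigma$ and the one-form $\Theta=d\Psi+\chi*d\sigma$ do not depend on the coordinate. The curvatures of $g$ satisfy $K_g\,dv_g=-\nabla^2\sigma\,d^2z$ and $k_g\,ds_g=(1+\partial_n\sigma)\,|dz|$. So Green's formula gives
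\[
\tfrac12\|d\Phi\|^2+Q\ol\Phi=\tfrac12\|d\varphi\|^2+\frac Q{2\pi}\Big(\int K_g\varphi\,dv_g+\oint k_g\varphi\,ds_g\Big)+Q^2\cA .
\]
By Stokes' theorem, the cross term in $\frac12\|\Theta\|^2$ is
\[
\frac1{2\pi}\,\chi\cdot\oint\sigma\,d\Psi=|\chi|^2\ol\sigma+\frac1{2\pi}\sum_j(\chi\cdot a_j)\,\sigma(x_j).
\]
Regularizing with $g$-balls instead of Euclidean balls adds $\sum_j\frac{|a_j|^2}{4\pi^2}\sigma(x_j)$. Hence
\[
\tfrac12\|d\Psi\|^2_\reg=\tfrac12\|\Theta\|^2_{\reg,g}-|\chi|^2\cA-\sum_j\Delta'(a_j)\sigma(x_j).
\]
The terms involving $\varphi$ and $\Theta$ are integrals of coordinate-free quantities. We can split them along $f(\Sone)$ and minimize on each side separately. This gives
\begin{equation}\label{eq-split}
S_{\min}(y)=S^\inn(L,y)+S^\out(R,G^\out(x),y)+(Q^2-|\chi|^2)\cA-\sum_j\Delta'(a_j)\sigma(x_j).
\end{equation}
It also shows that the outer minimizer, in the coordinate $G^\out$, depends only on $(R,G^\out(x),y)$. By Step 1, so does the conditional law of $\omega^\out$ given $y$.

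The function $E(L,y)=S^\inn(L,y)-\frac12\langle y,\Lambda_0y\rangle-Q\langle y^0,1\rangle$ is a quadratic polynomial in $y$ with smooth kernels, so it extends to distributions. The curve $f(\Sone)$ is a geodesic, so the inner disk has total curvature $2\pi$. Hence $E$ is unchanged when constants are added to $y$.

\medskip\noindent\emph{Step 3: the determinant.}
We use three classical identities for zeta-regularized determinants. Let $\mathcal Z$, $\mathcal Z^\inn$ and $\mathcal Z^\out$ be the determinants of the Dirichlet Laplacian of $g$ on $\D$ and on the two sides of $f(\Sone)$. The gluing formula \cite{BFK,Lee} states that
\[
\mathcal Z=\mathrm{const}\cdot\mathcal Z^\inn\,\mathcal Z^\out\,{\det}_\zeta(\Lambda_L+\Lambda_R^{\mathrm D}).
\]
The constant depends only on the metric near the curve, which is always the standard cylinder. Next, since $\Lambda_L+\Lambda_R^{\mathrm D}-B_*$ is smoothing, ${\det}_\zeta(\Lambda_L+\Lambda_R^{\mathrm D})=D(L,R)\,{\det}_\zeta B_*$ \cite{KV}. Finally, the Polyakov--Alvarez formula \cite{OPS} states that
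\[
\log\mathcal Z=\mathrm{const}-\tfrac13\cA-\frac1{4\pi}\oint k_g\,ds_g .
\]
The last integral depends only on $R$. Therefore, for some positive functions $d_1,d_2$,
\begin{equation}\label{eq-det}
D(L,R)=d_1(L)\,d_2(R)\,e^{-\cA(L,R)/3}.
\end{equation}

Insert \eqref{eq-split} and \eqref{eq-det} into \eqref{eq-trace}, and note that $n+6Q^2-6|\chi|^2=\cc-1$. With $r_1=d_1^{n/2}e^{-E}$, the law of $\omega^\out$ is
\begin{equation}\label{eq-fixedx}
C(L,R)\,e^{-(\cc-1)\cA/6}\,r_1(L,y)\prod_je^{\Delta'(a_j)\sigma(x_j)}
\end{equation}
times a measure which depends only on $(R,G^\out(x))$.

\medskip\noindent\emph{Step 4: the marked points.}
If there are no marked points, we are done. Otherwise we use Lemma~\ref{lem-M}.

In model (A), every $\Delta'(a_j)$ vanishes. The law just computed is a product of a law for $\Phi$, which does not involve $x$, and a law for $\Psi$. So we may integrate it against $\nu_\Phi(\partial\D)^{2Q/\gamma-1}\nu_\Phi(dx_1)$. By conformal covariance of the length measure, the image of this measure under $G^\out$ is a function of the exterior field alone. (For $\gamma=2$, covariance follows from the subcritical case and \cite{APS}.) This gives \eqref{eq-gauss}.

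In model (B), a Euclidean radius $\eps$ at $x_j$ corresponds to the $g$-radius $\eps_g\sim\eps e^{\sigma(x_j)}$. Thus
\[
\eps^{\beta_j^2/4}e^{\beta_j\Phi_\eps(x_j)/2}=(1+o(1))\,e^{\Delta(\beta_j)\sigma(x_j)}\;\eps_g^{\beta_j^2/4}e^{\beta_j\varphi_\eps(x_j)/2}.
\]
Given $y$, weight by the product over $j$ of the last two factors. By Girsanov's theorem, the limit is determined by $g$ near the $x_j$ and by the conditional mean and covariance of $\varphi$ in the outer annulus. So it depends only on $(R,G^\out(x),y)$. By \eqref{eq-shell}, the remaining factors combine with the product in \eqref{eq-fixedx} and with $\prod_jdx_j$ to give $\prod_je^{\sigma(x_j)}dx_j$. This is $g$-arc length in each variable, and in the coordinate $G^\out$ it depends only on $R$. We again obtain \eqref{eq-gauss}.
\end{proof}

\subsection{The law of the seam via pure gravity}\label{sec-ghost}

Write $Y(L,R)=C(L,R)e^{-25\cA(L,R)/6}$ for the scalar factor in \eqref{eq-gauss} when $\cc=26$. The next statement involves no fields.

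\begin{prop}\label{prop-ghost}
There are $\lambda,\alpha^\inn,\alpha^\out$ as in Theorem~\ref{thm-seam} and a function $r_0>0$ such that
\[
\cW_0(d\tau,dL,dR)=Y(L,R)^{-1}\,r_0(\tau,L)\,\lambda(d\tau)\,\alpha^\inn_\tau(dL)\,\alpha^\out_\tau(dR).
\]
\end{prop}

\begin{proof}
Take $\gamma=\sqrt{8/3}$ and $n=0$, so that $\cc=26$. We compute the law of $(\tau,L,R,y)$ under $\QD\times\cW$ in two ways. By \eqref{eq-gauge} and Proposition~\ref{prop-gauss}, it is
\begin{equation}\label{eq-first}
Y(L,R)\,r_1(L,y)\,\cW_0(d\tau,dL,dR)\,M_R(y\in dy).
\end{equation}

For the second computation, cut along the outer loop of the seam, and let $\cD,\cO$ be as in Lemma~\ref{lem-weld}. Embed $\cD$ in $\D$. In this embedding the outer loop is $\partial\D$ and the inner loop is sampled from $W$. The resulting measure on maps $f$ is M\"obius invariant. Let $\zeta$ be its $\sigma$-finite quotient, defined in the same way as $\cW_0$. The variables $\tau,L,y$ are the same whether computed in $\cD$ or in the whole surface. Within $\cD$, the role of $R$ is played by the fixed map $R_\tau(z)=e^{-\tau}z$. So $\zeta$ is a measure on pairs $(\tau,L)$.

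Let $\phi$ be the exterior field within $\cD$. It is a field on $\{e^{-\tau}<|z|<1\}$, and it determines $y$ and the length measure of $\partial\cD$. Apply Lemma~\ref{lem-weld}, and then apply \eqref{eq-gauge} and Proposition~\ref{prop-gauss} to $\cD$. We find that the law of $(\tau,L,\phi,\cO)$ is
\[
Y(L,R_\tau)\,r_1(L,y)\,\zeta(d\tau,dL)\,M_{R_\tau}(d\phi)\,\Gamma(\ell;d\cO),
\]
and that the marked point is conditionally uniform according to length.

The part of the whole surface outside $f(\Sone)$ is obtained by welding $\cO$ to the annulus carrying $\phi$, according to length, starting from the marked points. The outer loop is removable. So $R$ is a.e.\ a function of $\tau$, $\phi$, $\cO$ and the marked point, and this function does not involve $L$. Hence, for some s-finite kernel $\Gamma'$, the law of $(\tau,L,R,y)$ is
\begin{equation}\label{eq-second}
Y(L,R_\tau)\,r_1(L,y)\,\zeta(d\tau,dL)\,\Gamma'(\tau;dR,dy).
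\end{equation}

Choose $w(R,y)>0$ with $\int w(R,y)\,dM_R=1$ for every $R$. By \eqref{eq-gauss}, an $R$-dependent multiple of $r_1(\mathrm{id},y)e^{-\langle y,1\rangle^2}$ will do. Multiply \eqref{eq-first} and \eqref{eq-second} by $w(R,y)/r_1(L,y)$ and integrate out $y$. This gives
\[
Y(L,R)\,\cW_0(d\tau,dL,dR)=Y(L,R_\tau)\,\zeta(d\tau,dL)\,\alpha^\out_\tau(dR),\qquad \alpha^\out_\tau(dR):=\int_yw(R,y)\,\Gamma'(\tau;dR,dy).
\]
Finally, write the $\sigma$-finite measure $Y(L,R_\tau)\,\zeta(d\tau,dL)$ as a positive density $r_0$ times a probability measure, and disintegrate the latter as $\lambda(d\tau)\alpha_\tau^\inn(dL)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-seam}]
Multiply the formulas of Propositions~\ref{prop-gauss} and~\ref{prop-ghost}, and set $r=r_0r_1$.
\end{proof}

\subsection{The interaction for $\cc\neq26$}\label{sec-sharp}

The exponential factor in \eqref{eq-seam} cannot be absorbed into the other factors. This fact is not needed for the main theorems.

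\begin{prop}\label{prop-sharp}
There are no functions $\cA_1,\cA_2$ such that $\cA(L,R)=\cA_1(\tau,L)+\cA_2(\tau,R)$ holds $\cW_0$-a.e.
\end{prop}

\begin{proof}
By \eqref{eq-det} we may replace $\cA$ by $\log D$. Take $L_0=\mathrm{id}$, any $L_1\ne L_0$, and $R_b=e^{-T}L_b$ for $b\in\{0,1\}$. As $T\to\infty$, we have $\Lambda^{\mathrm D}_{R_b}=\Lambda_{L_b}+T^{-1}\Pi_b+O(e^{-2T})$ in trace norm, where $\Pi_b$ has rank one and $\langle1,\Pi_b1\rangle=1$. Hence
\[
\frac{D(L_0,R_0)\,D(L_1,R_1)}{D(L_0,R_1)\,D(L_1,R_0)}\longrightarrow\prod_k\frac{4u_k}{(1+u_k)^2},
\]
where the $u_k>0$ are the eigenvalues of $\Lambda_0^{-1}\Lambda_{L_1}$ on functions of mean zero. The kernel \eqref{eq-kernel} vanishes identically only for M\"obius maps. So some $u_k$ differs from $1$, and the limit is less than $1$. Fix a large $T$. By continuity in the smooth topology, the ratio stays below $1$ when the four arguments vary in small neighborhoods of $L_0,L_1,R_0,R_1$.

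The four curves $f_{L_a,R_b}$ extend to conformal embeddings into $\D$ of a common annulus $\{e^{-2t}<|z|<e^{2t}\}$. Consider pairs of loops going around thin annuli about the circles $|z|=e^{\pm t}$, with the rotation restricted so that the uniformizing map $s$ is close to the identity near $\Sone$. These have positive mass. By conformal restriction, each of the four maps $s\mapsto f_{L_a,R_b}\circ s$ preserves the measure, and it also preserves $\tau$.

By Proposition~\ref{prop-ghost}, there is therefore a set of $\tau$ of positive $\lambda$-measure for which $\alpha_\tau^\inn$ charges the neighborhoods of both $L_0$ and $L_1$, and $\alpha_\tau^\out$ charges those of both $R_0$ and $R_1$. An additive decomposition would force the ratio to equal $1$ a.e.\ on the product of these neighborhoods, which is a contradiction.
\end{proof}

\section{Open problems}

Rootedness was used only to give the chain \eqref{eq-T} a bounded jump rate.

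\begin{prob}
Does Theorem~\ref{thm-main} hold in model (B) for every local cut, for instance for a CLE gasket?
\end{prob}

Proposition~\ref{prop-sharp} shows that the value $26$ is necessary for the factorization along a seam. It does not give a converse to Theorem~\ref{thm-critical}.

\begin{prob}
If $\cc\ne26$, do the two sides of an SLE curve fail to be conditionally independent given $\cF^-$?
\end{prob}

\end{document}
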